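\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,algorithm}

\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\prox}{\mathrm{prox}}
\newcommand{\wF}{\widetilde{F}}
\newcommand{\im}{\mathrm{i}}
\allowdisplaybreaks

\begin{document}

\title{Polynomial-time convergence of the density matrix renormalization group below the first excited level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the minimization of the Rayleigh quotient of a nearest-neighbor Hamiltonian on a chain of $N$ sites. The standard method for this fractional program is the density matrix renormalization group (DMRG). Other algorithms are known to solve the problem in polynomial time when the spectral gap is bounded below, but such a guarantee has been missing for DMRG itself. We first prove that the minimizers of the DMRG subproblems obey a uniform area law, by estimating the $L_1/L_2$ ratio of Schmidt coefficients. We then show that the unmodified two-site DMRG, started at any state whose energy is below the first excited level by a fixed fraction of the gap, attains energy error $\epsilon$ within $\mathcal{O}(N^2\log(1/\epsilon))$ sweeps at a bond dimension polynomial in $N/\epsilon$. This energy threshold cannot be raised, and we give conditions under which two common initializations meet it. Finally, we give a bond expansion rule that can be read as a proximal step for an $L_1/L_2$ model. With this rule the guarantee extends to chains with an inverse-polynomial gap and logarithmic R\'enyi entropy.
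\end{abstract}

\section{Introduction}\label{sec:intro}

This paper is concerned with the fractional minimization problem
\begin{equation}\label{problem}
\min\left\{\frac{\ip{x}{Hx}}{\|x\|^2}:\ x\in\cH,\ x\neq0\right\},\qquad \cH:=(\C^d)^{\otimes N},
\end{equation}
where $N\ge3$ is the number of sites of a chain and $d\ge2$ is the dimension of a site. The following assumption is in force everywhere.

\begin{assumption}\label{ass}\leavevmode
\begin{enumerate}[\upshape(i)]
\item $H=\sum_{i=1}^{N-1}h_i$, where $h_i$ acts only on the sites $i$ and $i+1$, and $0\preceq h_i\preceq I$.
\item The smallest eigenvalue $\lambda_0$ of $H$ is simple, with unit eigenvector $\psi$.
\end{enumerate}
\end{assumption}

We call $\psi$ the ground state and the next eigenvalue $\lambda_1$ the first excited level. The gap is $\gamma:=\lambda_1-\lambda_0$. A family of chains is \emph{gapped} if $d$ is fixed and $\gamma\ge\gamma_0$ for some $\gamma_0>0$ independent of $N$. Bounded interactions of any fixed range take the form (i) after grouping sites, shifting and rescaling.

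Since $\dim\cH=d^N$, problem \eqref{problem} is treated in practice over matrix product states, also called tensor trains. These are the vectors whose rank across every cut of the chain is at most a \emph{bond dimension} $D$. The method of choice is White's DMRG \cite{White92,White93,Schollwoeck}. It sweeps along the chain, minimizes the quotient over two adjacent sites at a time, and restores the rank bound by a truncated singular value decomposition. The area law of Hastings \cite{Hastings07} explains why the ground state of a gapped chain has a good approximation of this form. It does not explain why DMRG finds one. Giving DMRG a polynomial-time guarantee is a long-standing problem; see the discussion in \cite{LVV}. Two lines of work bear on it.

The first line designs other algorithms. Hastings \cite{Hastings09} follows a gapped path of Hamiltonians by time evolution and compression of matrix product states. Landau, Vazirani and Vidick \cite{LVV} gave a polynomial-time algorithm for gapped chains that needs no initial guess, and Arad, Landau, Vazirani and Vidick \cite{ALVV} gave a faster one. These results settle the complexity of problem \eqref{problem} for gapped chains. However, the algorithms apply approximate ground state projectors explicitly, and their analysis does not cover the iterates of DMRG.

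The second line analyzes the sweeps directly. For the one-site method \cite{HRS}, Rohwedder and Uschmajew \cite{RU} proved local linear convergence near a nondegenerate minimizer of exactly the prescribed rank. The neighborhood and the rate are not controlled as $N$ grows. Global statements are available under assumptions on the ranks or singular values met during the iteration \cite{EHK,Uschmajew15}, and they concern stationary points. For linear systems, Dolgov and Savostyanov \cite{DS} obtained a geometric rate by enriching the subspaces with an approximate residual, but without a polynomial bound on the ranks this requires. For the two-site method there is a further obstacle: truncation can increase the energy. The recent study \cite{BFHP} notes that DMRG, once it reaches its maximal rank, may stop at local minima of unknown quality.

Some hypothesis on the initial point is unavoidable. DMRG can be trapped on very simple chains, and related variational problems are computationally hard \cite{Eisert,SCV}. The question is therefore from which initial points DMRG is guaranteed to be efficient. We answer it in terms of the initial energy.

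Our approach has parallels with the treatment of fractional programs by Zhou, Zhang and Li \cite{ZZL}. They write $f/g$ as the maximum over $c$ of $2cf-c^2fg$, alternate this maximization with a proximal step, and apply the scheme to the $L_1/L_2$ ratio, a scale-invariant measure of sparsity. Their analysis pairs each new iterate with the subgradients of the preceding step, so that no continuity of subgradients is needed. In our setting, the analogue of sparsity is low rank. The subspaces stored in the preceding sweep resemble the subgradients, and the $L_1/L_2$ ratio of the Schmidt coefficients controls the bond dimension. The results are as follows.

First, we prove an area law for the subproblems (Theorem \ref{thm:area}). Suppose that the minimum of \eqref{problem} over a product subspace lies below $\lambda_1$ by a fixed fraction of the gap. Then the minimizer loses weight at most $CD^{-1/p}$ under truncation to rank $D$. For gapped chains, $C$ and $p$ depend neither on $N$ nor on the subspace. This bounds every truncation error of DMRG in advance.

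Second, we prove that the unmodified two-site DMRG solves \eqref{problem} for gapped chains in polynomial time from any initial energy at most $\lambda_1-2\beta\gamma$, where $\beta>0$ is an arbitrary constant (Theorem \ref{thm:main}). It needs $\mathcal{O}(N^2\log(1/\epsilon))$ sweeps at a bond dimension $(N/\epsilon)^{\mathcal{O}(1)}$. Nothing is assumed about the singular values of the iterates. To our knowledge, this is the first polynomial-time guarantee for DMRG on general gapped chains.

Third, we use a thresholding rule, which can be read as a proximal step of \cite{ZZL}, to select the directions by which a bond is enlarged. The cost of the resulting variant is polynomial, with absolute exponents, in $N$, $1/\gamma$, $1/\epsilon$ and the $L_1/L_2$ ratio of the ground state (Theorem \ref{thm:prox}). In particular, the gap may close polynomially.

Fourth, we examine the initial point. Continuation along a gapped path supplies an admissible one, and so does White's growth procedure when each half of the chain is insensitive to the far end (Corollary \ref{cor:init}). Conversely, DMRG can stall at energy exactly $\lambda_1$, and a random product start can succeed with exponentially small probability (Proposition \ref{prop:sharp}).

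These are results about DMRG. They do not improve the running times of \cite{LVV,ALVV}, and the exponent in Theorem \ref{thm:main} grows as the gap shrinks.

Section \ref{sec:prelim} fixes the notation. Section \ref{sec:sub} relates problem \eqref{problem} to its restrictions to subspaces. Section \ref{sec:dmrg} describes and analyzes DMRG, and Section \ref{sec:prox} treats the proximal variant. Section \ref{sec:init} is devoted to the initial point.

\section{Notation and preliminaries}\label{sec:prelim}

Inner products are linear in the second argument. The symbol $\|\cdot\|$ stands for the Euclidean norm of a vector and the spectral norm of an operator, and $P_S$ is the orthogonal projector onto a subspace $S$. The tensor product of the sites $a,\dots,b$ is written $\cH_{[a,b]}$, and it is $\C$ when $a>b$. We count arithmetic operations, charging $\mathcal{O}(m^3)$ for an eigenvalue or singular value decomposition of order $m$. Inexact eigenvectors are discussed after Theorem \ref{thm:main}.

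\subsection{Schmidt coefficients and the $L_1/L_2$ ratio}

For $1\le i\le N-1$, the \emph{cut} $i$ is the splitting $\cH=\cH_{[1,i]}\otimes\cH_{[i+1,N]}$. Across it, a vector $z$ has a Schmidt (singular value) decomposition $z=\sum_j\sigma_j\,u_j\otimes v_j$ with $\sigma_1\ge\sigma_2\ge\dots>0$. The spans of the $u_j$ and of the $v_j$ are the \emph{left} and \emph{right supports} of $z$. A \emph{product subspace} for the cut $i$ is a subspace $\mathcal{A}\otimes\mathcal{B}$ with $\mathcal{A}\subseteq\cH_{[1,i]}$ and $\mathcal{B}\subseteq\cH_{[i+1,N]}$. If it contains $z$, then it contains each term $u_j\otimes v_j$.

We put $\|z\|_{*,i}:=\sum_j\sigma_j$, so that $\|z\|_{*,i}/\|z\|$ is the $L_1/L_2$ ratio of the Schmidt coefficients. For operators $X$ and $Y$ on the two sides of the cut, we have the standard inequalities
\begin{equation}\label{eq:nuclear}
\|(X\otimes Y)z\|_{*,i}\le\|X\|\,\|Y\|\,\|z\|_{*,i},\qquad |\ip{z}{z'}|\le\|z\|_{*,i}\,\sigma_1(z').
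\end{equation}
Let $\cT_{i,D}z$ be the sum of the first $D$ terms of the decomposition, and let $\tau_{i,D}(z):=\|z-\cT_{i,D}z\|$. This is the distance from $z$ to the vectors of rank at most $D$ across the cut. Hence $\tau_{i,D}$ is $1$-Lipschitz and absolutely homogeneous. Since $\sigma_j\le\|z\|_{*,i}/D$ for $j>D$, we have
\begin{equation}\label{eq:stechkin}
\tau_{i,D}(z)\le\|z\|_{*,i}/\sqrt{D}.
\end{equation}

\subsection{The area law}

We use two measures of the entanglement of the ground state:
\[
\rho:=\max_i\|\psi\|_{*,i},\qquad \Sigma:=\max_i\sum_j\sigma_{i,j}^2\ln\big(1/\sigma_{i,j}^2\big),
\]
where the $\sigma_{i,j}$ are the Schmidt coefficients of $\psi$ across the cut $i$. Thus $\Sigma$ is the largest von Neumann entropy, and $2\ln\rho$ is the largest R\'enyi entropy of order $1/2$. The next theorem is the only nonelementary result on which our proofs rely.

\begin{theorem}[Hastings \cite{Hastings07}; see also \cite{AKLV}]\label{thm:hastings}
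For every $d$ and every $\gamma_0>0$ there is a finite constant $\Sigma_0(d,\gamma_0)$ with the following property. If $H$ satisfies Assumption \ref{ass} and $\gamma\ge\gamma_0$, then $\Sigma\le\Sigma_0(d,\gamma_0)$, whatever the value of $N$.
\end{theorem}

\subsection{The min-max reformulation}

Let $M:=H-\lambda_0I$, so that $0\preceq M\preceq NI$ and $\gamma\le N$. Up to a constant, the objective of \eqref{problem} is
\[
F:=f/g,\qquad f(x):=\ip{x}{Mx},\quad g(x):=\|x\|^2.
\]
The value $F(x)$ is the energy error of $x$. None of the algorithms below needs to know $\lambda_0$. By the spectral theorem, every unit vector $x$ satisfies
\begin{equation}\label{eq:overlap}
\gamma\big(1-|\ip{\psi}{x}|^2\big)\le F(x)\le N\big(1-|\ip{\psi}{x}|^2\big).
\end{equation}

Following \cite{ZZL}, set $\wF(x,c):=2cf(x)-c^2f(x)g(x)$. For any $f\ge0$ and $g>0$, one has
\begin{equation}\label{eq:minmax}
f/g-\wF(\cdot,c)=fg\,(1/g-c)^2,
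\end{equation}
so $f/g=\max_c\wF(\cdot,c)$, with maximizer $c=1/g$. At a unit vector the maximizer is $c=1$. Taking gradients with respect to $\mathrm{Re}\ip{\cdot}{\cdot}$, we obtain the usual residual
\[
R(x):=\tfrac12\nabla_x\wF(x,1)=Mx-F(x)x,\qquad \ip{x}{R(x)}=0 .
\]

\section{The connections between problem \eqref{problem} and its restrictions to subspaces}\label{sec:sub}

Every step of DMRG minimizes $F$ over a subspace. In this section we show that such a restricted problem inherits both the gap and the low entanglement of \eqref{problem}, provided that its optimal value is below $\gamma$. We fix $\beta\in(0,1)$ and begin with some Rayleigh--Ritz estimates.

\begin{lemma}\label{lem:ritz}
Let $S\subseteq\cH$ be a subspace, and let $y$ be a unit minimizer of $F$ on $S$ with $F(y)\le(1-\beta)\gamma$. Define the operator $K:=P_SM|_S-F(y)I$ on $S$. Let $x\in S$ be a unit vector and put $a:=F(x)-F(y)$.
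\begin{enumerate}[\upshape(i)]
\item The kernel of $K$ is $\C y$, and its other eigenvalues lie in $[\beta\gamma,N]$.
\item We have $a\le N(1-|\ip{y}{x}|^2)$ and $\|P_SR(x)\|^2\le Na$.
\item If $\ip{y}{x}\ge0$, then $\|M(x-y)\|^2\le2Na/\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The smallest eigenvalue of $P_SM|_S$ is $F(y)$. By the Courant--Fischer theorem, all the others are at least $\gamma$. This gives (i).

Since $a=\ip{x}{Kx}$, statement (i) implies
\begin{equation}\label{eq:localgap}
\beta\gamma\big(1-|\ip{y}{x}|^2\big)\le a\le N\big(1-|\ip{y}{x}|^2\big).
\end{equation}
The vector $P_SR(x)=Kx-ax$ is the component of $Kx$ orthogonal to $x$. As $K^2\preceq NK$, we get $\|P_SR(x)\|^2\le\|Kx\|^2\le Na$. This proves (ii).

For (iii), let $t:=\ip{y}{x}\in[0,1]$. By \eqref{eq:localgap}, $\|x-y\|^2=2(1-t)\le2(1-t^2)\le2a/(\beta\gamma)$. From $Ky=0$ we have $a=\ip{x-y}{K(x-y)}$, and therefore
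\[
f(x-y)=a+F(y)\|x-y\|^2\le a+\frac{2(1-\beta)}{\beta}\,a\le\frac{2a}{\beta}.
\]
It remains to use $M^2\preceq NM$.
\end{proof}

Only one term of $H$ crosses a given cut, and this remains so after compression to a product subspace. As a result, the $L_1/L_2$ ratio grows at a bounded rate under the compressed dynamics. Estimates of this kind for the R\'enyi entropy of order $1/2$ appear in \cite{KK}. We include the short proof.

\begin{lemma}\label{lem:growth}
In the setting of Lemma \ref{lem:ritz}, let $S=\mathcal{A}\otimes\mathcal{B}$ be a product subspace for the cut $i$. Then
\[
\|e^{\im tK}z\|_{*,i}\le e^{d^2|t|}\,\|z\|_{*,i}\qquad\text{for all $z\in S$ and $t\in\mathbb{R}$.}
\]
\end{lemma}

\begin{proof}
Write $K=K_0+K_1$ with $K_1:=P_Sh_i|_S$. Since $P_S=P_{\mathcal{A}}\otimes P_{\mathcal{B}}$, we have $K_0=X\otimes I+I\otimes Y$ for Hermitian operators $X$ on $\mathcal{A}$ and $Y$ on $\mathcal{B}$. Thus $e^{\im sK_0}$ is a tensor product of unitaries and preserves $\|\cdot\|_{*,i}$.

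Expanding $h_i$ in the matrix units of the site $i$ writes it as a sum of $d^2$ tensor products of contractions. The same is then true of $K_1$. By \eqref{eq:nuclear}, $\|K_1z\|_{*,i}\le d^2\|z\|_{*,i}$, and the exponential series gives $\|e^{\im sK_1}z\|_{*,i}\le e^{d^2|s|}\|z\|_{*,i}$. The claim follows from the Lie product formula $e^{\im tK}=\lim_{m\to\infty}(e^{\im tK_0/m}e^{\im tK_1/m})^m$.
\end{proof}

A gap and a bounded coupling across a cut do not by themselves limit the entanglement of a ground state. The counterexample in \cite{AHLNSV} even has the shape of a DMRG subproblem, with two small sites between two large blocks. Here we have more information: the minimizer overlaps with $\psi$, and $P_S$ does not increase $\|\cdot\|_{*,i}$. We amplify this overlap by a spectral filter, in the spirit of \cite{Hastings07,AKLV}. The filter is used only in the proof. Define
\begin{equation}\label{eq:rp}
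r:=e^{4\Sigma/\beta},\qquad p:=1+\frac{e\,d^2}{\beta\gamma}.
\end{equation}

\begin{theorem}\label{thm:area}
Let $S$ be any product subspace for the cut $i$, and let $y$ be a unit minimizer of $F$ on $S$ with $F(y)\le(1-\beta)\gamma$. Then
\[
\tau_{i,D}(y)^2\le\frac{56}{\beta}\Big(\frac{r}{D}\Big)^{1/p}\qquad\text{for every integer $D\ge1$.}
\]
\end{theorem}

\begin{proof}
We may assume $D\ge r$, because otherwise the right side exceeds $1$.

We first construct a vector of low rank in $S$ that overlaps with $y$. Let $r':=\lfloor r\rfloor$. The Schmidt coefficients of $\psi$ satisfy $\sigma_{i,j}^2\le1/j$, so $\ln(r'+1)\,\tau_{i,r'}(\psi)^2\le\Sigma$. As $\ln(r'+1)>4\Sigma/\beta$, we obtain $\tau_{i,r'}(\psi)\le\sqrt\beta/2$. By \eqref{eq:overlap}, $|\ip{y}{\psi}|\ge\sqrt\beta$. Using $P_Sy=y$ and \eqref{eq:nuclear}, we see that $\phi:=P_S\cT_{i,r'}\psi$ satisfies
\begin{equation}\label{eq:seed}
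\|\phi\|\le1,\qquad \|\phi\|_{*,i}\le\sqrt r,\qquad |\ip{y}{\phi}|\ge\sqrt\beta/2 .
\end{equation}

Next let $T:=e/(\beta\gamma)$ and
\[
\Phi:=\frac1{2T}\int_{-T}^{T}e^{\im tK}\,dt .
\]
This operator fixes $y$. It multiplies an eigenvector of $K$ with eigenvalue $\lambda\ge\beta\gamma$ by $\sin(T\lambda)/(T\lambda)$, a number of modulus at most $1/e$. Since $d^2T=p-1$, Lemmas \ref{lem:ritz}(i) and \ref{lem:growth} show that, for every integer $\ell\ge0$,
\[
\|\Phi^\ell\phi-\ip{y}{\phi}y\|\le e^{-\ell},\qquad \|\Phi^\ell\phi\|_{*,i}\le e^{(p-1)\ell}\sqrt r .
\]
Together with \eqref{eq:stechkin} and \eqref{eq:seed}, these bounds yield
\begin{equation}\label{eq:balance}
\frac{\sqrt\beta}{2}\,\tau_{i,D}(y)\le\tau_{i,D}\big(\ip{y}{\phi}y\big)\le e^{-\ell}+e^{(p-1)\ell}\sqrt{r/D}.
\end{equation}

Finally, put $s:=(r/D)^{1/(2p)}\le1$ and $\ell:=\lfloor\ln(1/s)\rfloor$. Then $e^{-\ell}\le es$, and the last term of \eqref{eq:balance} is at most $s^{1-p}s^p=s$. The theorem follows because $4(e+1)^2<56$.
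\end{proof}

\section{The two-site DMRG algorithm}\label{sec:dmrg}

In this section we state DMRG, estimate the progress made in one sweep, and combine this estimate with Theorem \ref{thm:area}.

\subsection{DMRG and its interpretations}

A \emph{right frame} is a family of subspaces $V_i\subseteq\cH_{[i+1,N]}$, $1\le i\le N$, such that $V_N=\C$ and $V_i\subseteq\C^d\otimes V_{i+1}$ for $i<N$. It \emph{carries} $x$ if $x\in\C^d\otimes V_1$. Choosing orthonormal bases of the $V_i$ gives the usual right-canonical matrix product representation of $x$, with bond dimensions $\dim V_i$. For instance, the right supports of $x$ form such a frame. Algorithm \ref{alg} describes one sweep in these terms.

\begin{algorithm}[ht]
\caption{One sweep of the two-site DMRG with bond dimension $D$.}\label{alg}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{lp{0.82\textwidth}}
\textbf{Step 0.} & Input a unit vector $x^0$ and a right frame $(V_i)$ carrying it. Set $U_0:=\C$ and $i\leftarrow1$.\\
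\textbf{Step 1.} & Set $\widehat V_i:=\C^d\otimes V_{i+1}$.\\
\textbf{Step 2.} & Compute a unit minimizer $y^i$ of $F$ on $S_i:=U_{i-1}\otimes\C^d\otimes\widehat V_i$.\\
\textbf{Step 3.} & Set $x^i:=\cT_{i,D}y^i/\|\cT_{i,D}y^i\|$.\\
\textbf{Step 4.} & Let $U_i$ be the left support of $x^i$ across the cut $i$. If $i=N-1$, output $x^{N-1}$ and $(U_j)$. Otherwise set $i\leftarrow i+1$ and go to \textbf{Step 1}.
\end{tabular}
\end{algorithm}

The analysis will cover a slightly wider class of sweeps. In a \emph{general sweep}, Step 1 may choose any subspace with $V_i\subseteq\widehat V_i\subseteq\C^d\otimes V_{i+1}$, and Step 3 may choose any unit vector $x^i\in S_i$. Each $S_i$ is a product subspace for the cut $i$, so Algorithm \ref{alg} is a general sweep. By induction on $i$, every general sweep satisfies
\begin{equation}\label{eq:invariant}
x^{i-1}\in U_{i-1}\otimes\C^d\otimes V_i\subseteq S_i,\qquad U_i\subseteq U_{i-1}\otimes\C^d .
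\end{equation}
We make three observations.

First, when the chain is read from right to left, the subspaces $U_i$ form a right frame carrying $x^{N-1}$. The next sweep runs on this reflected chain, which has the same $\gamma$, $\Sigma$ and $\rho$. We write $z^k$ for the vector obtained after $k$ sweeps, and $D_0$ for the largest dimension in the initial frame.

Second, suppose that all $U_i$ and $V_i$ have dimension at most $D$. Then Step 2 is a Hermitian eigenvalue problem of order at most $d^2D^2$, whose matrix is obtained by the standard recursion for the block operators \cite{Schollwoeck}. A sweep therefore costs $\mathcal{O}(Nd^6D^6)$ operations, even with dense linear algebra.

Third, the subspaces $V_i$ stay frozen during a sweep while the iterate moves. They were selected by truncation, and $2\cT_{i,D}z$ is a subgradient at $z$ of the convex function $\|\cT_{i,D}(\cdot)\|^2$. Like the subgradients in \cite{ZZL}, they need not depend continuously on the iterate. We shall never compare old subspaces with new ones. This is why no small singular value enters our bounds.

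\subsection{Convergence analysis for DMRG}

Consider a general sweep. Let $P_i$ be the projector onto $\cH_{[1,i]}\otimes V_i$, so that $P_1\preceq\dots\preceq P_N=I$. Put $\Pi_0:=P_1$ and $\Pi_i:=P_{i+1}-P_i$ for $1\le i\le N-1$. These projectors are mutually orthogonal and sum to $I$. For $i\ge1$, the range of $\Pi_i$ is $\cH_{[1,i]}\otimes W_i$, where $W_i$ is the orthogonal complement of $V_i$ in $\C^d\otimes V_{i+1}$. We apply the old projectors to the new residuals:
\begin{equation}\label{eq:G}
G_0:=\Pi_0R(x^0),\qquad G_i:=\Pi_iR(x^{i-1})\quad(1\le i\le N-1).
\end{equation}

For a fixed matrix product state, it is known that the residual of a nearest-neighbor Hamiltonian is a sum of two-site variations \cite{HLOVV,HHS}. The following lemma is a version of this fact for a state that changes during the sweep.

\begin{lemma}\label{lem:residual}
In a general sweep, $G_i\in U_{i-1}\otimes\C^d\otimes W_i$ for $1\le i\le N-1$, and
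\begin{equation}\label{eq:decomp}
R(x^0)=\sum_{i=0}^{N-1}G_i+\sum_{j=1}^{N-2}(I-P_{j+1})M(x^{j-1}-x^j).
\end{equation}
\end{lemma}

\begin{proof}
Let $i\ge1$. By \eqref{eq:invariant}, $\Pi_ix^{i-1}=0$. For $j<i$, the term $h_j$ acts within the sites $1,\dots,i$ and so commutes with $\Pi_i$. Hence
\[
G_i=\Pi_i\sum_{j\ge i}h_j\,x^{i-1}.
\]
The operator on the right acts trivially on the sites $1,\dots,i-1$. Thus $G_i$, like $x^{i-1}$, belongs to $U_{i-1}\otimes\cH_{[i,N]}$. It also belongs to the range of $\Pi_i$, and the first claim follows.

Since the $\Pi_i$ sum to $I$, we have
\[
R(x^0)-\sum_{i=0}^{N-1}G_i=\sum_{i=2}^{N-1}\Pi_i\sum_{j=1}^{i-1}\big(R(x^{j-1})-R(x^j)\big)=\sum_{j=1}^{N-2}(I-P_{j+1})\big(R(x^{j-1})-R(x^j)\big).
\]
Both $x^{j-1}$ and $x^j$ lie in $S_j$, which is annihilated by $I-P_{j+1}$. This gives \eqref{eq:decomp}.
\end{proof}

We denote the gain in Step 2 and the loss in Step 3 by
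\[
a_i:=F(x^{i-1})-F(y^i)\ge0,\qquad b_i:=F(x^i)-F(y^i)\ge0,
\]
and their sums over the sweep by $A$ and $B$. Then $F(x^{N-1})=F(x^0)-A+B$. For $\mu\ge0$ and $i\ge1$, let $G_i^\mu$ be the sum of those terms of the Schmidt decomposition of $G_i$ across the cut $i$ whose coefficients exceed $\mu$. In particular, $G_i^0=G_i$. Finally, set
\begin{equation}\label{eq:q}
q:=\frac{\beta^2\gamma}{5N^2}\in(0,1).
\end{equation}
The next proposition is used with $\mu=0$ in this section and with $\mu>0$ in Section \ref{sec:prox}.

\begin{proposition}\label{prop:sweep}
Let $\mu\ge0$. Suppose that a general sweep satisfies $F(x^{i-1})\le(1-\beta)\gamma$ and $G_i^\mu\in S_i$ for $1\le i\le N-1$. Then $\|G_i^\mu\|^2\le Na_i$ for these $i$, and
\begin{equation}\label{eq:sweep}
F(x^0)\le\frac{N\mu\rho}{\sqrt\beta}+\sqrt{\frac{F(x^0)\,(A+B)}{q}} .
\end{equation}
\end{proposition}

\begin{proof}
Multiplying the iterates by unimodular scalars changes neither the subspaces nor the energies. We may therefore assume that $\ip{y^i}{x^{i-1}}\ge0$ and $\ip{y^i}{x^i}\ge0$ for all $i$. Since $F(y^i)\le F(x^{i-1})$, Lemma \ref{lem:ritz} applies on every $S_i$.

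Define $\xi_1:=G_0+G_1^\mu$ and $\xi_i:=G_i^\mu$ for $i\ge2$. Then $\xi_i\in S_i$, because $G_0\in\C^d\otimes V_1\subseteq S_1$. Both $G_i^\mu$ and $G_i-G_i^\mu$ lie in the range of $\Pi_i$, and they are orthogonal to each other. Consequently the $\xi_i$ are mutually orthogonal, and
\[
\|\xi_i\|^2=\ip{\xi_i}{R(x^{i-1})}\le\|\xi_i\|\,\|P_{S_i}R(x^{i-1})\|.
\]
Lemma \ref{lem:ritz}(ii) now gives $\|G_i^\mu\|^2\le\|\xi_i\|^2\le Na_i$.

By \eqref{eq:decomp}, we can write $R(x^0)=\sum_{i=1}^{N-1}(G_i-G_i^\mu)+\zeta$ with
\[
\zeta:=\sum_{i=1}^{N-1}\xi_i+\sum_{j=1}^{N-2}(I-P_{j+1})M(x^{j-1}-x^j).
\]
Two applications of Lemma \ref{lem:ritz}(iii) show that $\|M(x^{j-1}-x^j)\|\le\sqrt{2N/\beta}\,(\sqrt{a_j}+\sqrt{b_j})$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:zeta}
\|\zeta\|\le\sqrt{NA}+2\sqrt{\frac{N(N-2)(A+B)}{\beta}}\le N\sqrt{\frac{5(A+B)}{\beta}},
\end{equation}
where the last step uses $1+2\sqrt{N-2}\le\sqrt{5N}$.

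We test the residual against $\psi^\perp:=\psi-\ip{x^0}{\psi}x^0$. From $R(x^0)\perp x^0$, $M\psi=0$ and \eqref{eq:overlap}, we obtain
\[
|\ip{\psi^\perp}{R(x^0)}|=F(x^0)\,|\ip{\psi}{x^0}|\ge\sqrt\beta\,F(x^0),\qquad \|\psi^\perp\|^2\le F(x^0)/\gamma .
\]
For $i\ge1$, the range of $\Pi_i$ is orthogonal to $x^0$. Hence \eqref{eq:nuclear} gives
\[
|\ip{\psi^\perp}{G_i-G_i^\mu}|=|\ip{\psi}{G_i-G_i^\mu}|\le\rho\mu .
\]
It follows that $\sqrt\beta\,F(x^0)\le N\mu\rho+\sqrt{F(x^0)/\gamma}\,\|\zeta\|$. Inserting \eqref{eq:zeta} and dividing by $\sqrt\beta$ proves \eqref{eq:sweep}.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $\beta\in(0,1/2)$ and $0<\epsilon\le\beta\gamma$, and let $r$, $p$ and $q$ be given by \eqref{eq:rp} and \eqref{eq:q}. Run the two-site DMRG from a unit vector $z^0$ with
\begin{equation}\label{eq:start}
\ip{z^0}{Hz^0}\le\lambda_1-2\beta\gamma,
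\end{equation}
at any bond dimension
\begin{equation}\label{eq:D}
D\ge D_\star:=r\left(\frac{1120\,N^4}{\beta^3\gamma\,\epsilon}\right)^{p}.
\end{equation}
Then, for every $k\ge0$,
\begin{equation}\label{eq:rate}
F(z^k)\le(1-q)^kF(z^0)+\epsilon/2 .
\end{equation}
In particular, $\ip{z^k}{Hz^k}\le\lambda_0+\epsilon$ and $|\ip{\psi}{z^k}|^2\ge1-\epsilon/\gamma$ whenever
\[
k\ge\frac{5N^2}{\beta^2\gamma}\ln\frac{2\gamma}{\epsilon}.
\]
For a gapped family and fixed $\beta$, the number $D_\star$ is bounded by a polynomial in $N$ and $1/\epsilon$. With $D$ chosen as such a polynomial, the total cost is polynomial in $N$, $1/\epsilon$ and $D_0$.
\end{theorem}

\begin{proof}
Condition \eqref{eq:start} says that $F(z^0)\le(1-2\beta)\gamma$. Put
\[
w:=\frac{q\epsilon}{4N^2}=\frac{\beta^2\gamma\epsilon}{20N^4}.
\]
Condition \eqref{eq:D} is equivalent to $56\beta^{-1}(r/D)^{1/p}\le w$.

We prove \eqref{eq:rate} by induction on $k$. It is clear for $k=0$. Assume it for some $k$, and consider the sweep with $x^0=z^k$.

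We first show, by an inner induction on $i$, that
\begin{equation}\label{eq:inner}
F(x^{i-1})\le(1-\beta)\gamma\quad\text{and}\quad b_i\le Nw\qquad(1\le i\le N-1).
\end{equation}
If $b_j\le Nw$ for all $j<i$, then
\[
F(y^i)\le F(x^{i-1})\le F(z^k)+N^2w\le(1-2\beta)\gamma+\frac\epsilon2+\frac{q\epsilon}{4}\le(1-\beta)\gamma .
\]
Theorem \ref{thm:area} therefore applies to $S_i$ and gives $1-|\ip{y^i}{x^i}|^2=\tau_{i,D}(y^i)^2\le w$. By Lemma \ref{lem:ritz}(ii), $b_i\le Nw$. This proves \eqref{eq:inner}, and so $B\le N^2w=q\epsilon/4$.

In Algorithm \ref{alg} we have $W_i\subseteq\widehat V_i$, so $G_i\in S_i$ by Lemma \ref{lem:residual}. Proposition \ref{prop:sweep} with $\mu=0$ yields $A+B\ge qF(z^k)$. Hence
\[
F(z^{k+1})=F(z^k)-(A+B)+2B\le(1-q)F(z^k)+q\epsilon/2,
\]
which gives \eqref{eq:rate} for $k+1$.

The bounds on the energy and the overlap follow from \eqref{eq:rate}, $F(z^0)\le\gamma$ and \eqref{eq:overlap}. For a gapped family and fixed $\beta$, the exponent $p$ is bounded, and $r$ is bounded by Theorem \ref{thm:hastings}. Each sweep costs $\mathcal{O}(Nd^6\max\{D,D_0\}^6)$ operations, which proves the last assertion.
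\end{proof}

The proof uses Step 3 only through the inequality $1-|\ip{y^i}{x^i}|^2\le w$. It therefore covers two common variations. One may keep, at each step, the fewest Schmidt terms for which the discarded weight is at most $w$. Then \eqref{eq:rate} holds, and by Theorem \ref{thm:area} no more than $\lceil D_\star\rceil$ terms are ever kept. One may also truncate an approximate eigenvector $\widehat y\in S_i$ with $\|\widehat y-y^i\|\le\sqrt w/3$, if the constant $1120$ in \eqref{eq:D} is multiplied by $9$. Indeed, in that case
\[
\|\cT_{i,D}\widehat y-y^i\|\le\tau_{i,D}(y^i)+2\|\widehat y-y^i\|\le\sqrt w .
\]

\section{A proximal bond expansion for small gaps}\label{sec:prox}

The exponent $p$ is of order $1/\gamma$, so Theorem \ref{thm:main} gives no polynomial bound when the gap closes. In this section we avoid truncation altogether. Instead we enlarge each bond by a few directions, selected through an $L_1/L_2$ model.

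At the step $i$ of a sweep, the new directions form the product subspace $\mathcal{C}_i:=U_{i-1}\otimes\C^d\otimes W_i$. For $\mu>0$, consider
\begin{equation}\label{eq:model}
\min\left\{\frac{2\mu\|u\|_{*,i}}{\|x^{i-1}+u\|}+F(x^{i-1}+u):\ u\in\mathcal{C}_i\right\}.
\end{equation}
This is a fractional program of the class studied in \cite{ZZL}. Applying \eqref{eq:minmax} to its first term turns it into
\[
\min_{u\in\mathcal{C}_i}\ \max_{c\in\mathbb{R}}\ 2\mu\|u\|_{*,i}\big(2c-c^2\|x^{i-1}+u\|\big)+F(x^{i-1}+u).
\]
We take one step of \cite[Algorithm 1]{ZZL} from $u=0$. The maximization gives $c=1$, and the numerator vanishes at $u=0$. By Lemma \ref{lem:residual}, the gradient of the last term along $\mathcal{C}_i$ is $2G_i$. With stepsize $\alpha>0$, the proximal step is therefore
\[
\prox_{2\alpha\mu\|\cdot\|_{*,i}}(-2\alpha G_i)=-2\alpha\,\prox_{\mu\|\cdot\|_{*,i}}(G_i).
\]
The map on the right soft-thresholds the Schmidt coefficients at the level $\mu$ \cite{CCS}. So the step has the same right support as $G_i^\mu$, whatever $\alpha$ is. We add this support to the bond and let the eigenvalue problem in Step 2 replace the line search.

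Accordingly, the \emph{proximal DMRG} is Algorithm \ref{alg} with Steps 1 and 3 replaced by
\begin{equation}\label{eq:proxrule}
\widehat V_i:=V_i\oplus\big(\text{right support of }\prox_{\mu\|\cdot\|_{*,i}}(G_i)\big),\qquad x^i:=y^i .
\end{equation}
Since $G_i=P_{\mathcal{C}_i}Hx^{i-1}$, computing it takes one multiplication by the two-site matrix. Enlarging a bond by dominant singular vectors of a two-site residual is established practice \cite{ZVFVH,GLvD}, and \eqref{eq:proxrule} is a thresholded form of that rule. The use of the duality in \eqref{eq:nuclear} is familiar from greedy low-rank minimization \cite{SGS}. What we add is the following guarantee.

\begin{theorem}\label{thm:prox}
Let $\beta\in(0,1)$, $\epsilon>0$ and $0<\mu\le\sqrt\beta\,\epsilon/(2N\rho)$. Run the proximal DMRG from a unit vector $z^0$ with $\ip{z^0}{Hz^0}\le\lambda_1-\beta\gamma$. Then
\[
F(z^k)\le\max\big\{\epsilon,\ (1-q/4)^kF(z^0)\big\}\qquad\text{for every $k\ge0$,}
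\]
and no bond dimension ever exceeds $D_0+N\gamma/\mu^2$. For the largest admissible $\mu$, this bound equals
\[
D_0+\frac{4N^3\gamma\rho^2}{\beta\epsilon^2}.
\]
\end{theorem}

\begin{proof}
We have $b_i=0$ at every step, so the energy never increases and $F(x^{i-1})\le(1-\beta)\gamma$ throughout. By Lemma \ref{lem:residual}, the left support of $G_i^\mu$ lies in $U_{i-1}\otimes\C^d$ and its right support lies in $W_i$. Thus \eqref{eq:proxrule} defines a general sweep with $G_i^\mu\in S_i$, and Proposition \ref{prop:sweep} applies.

If $F(z^k)>\epsilon$, then the first term on the right of \eqref{eq:sweep} is at most $F(z^k)/2$. It follows that $A\ge qF(z^k)/4$, that is, $F(z^{k+1})\le(1-q/4)F(z^k)$. If $F(z^k)\le\epsilon$, then also $F(z^{k+1})\le\epsilon$. This proves the first claim.

Let $m_i$ be the rank of $G_i^\mu$ across the cut $i$. Then $\dim U_i\le\dim\widehat V_i=\dim V_i+m_i$, and Proposition \ref{prop:sweep} gives $m_i\mu^2\le\|G_i^\mu\|^2\le Na_i$. The gains $a_i$, summed over all steps of all sweeps, total at most $F(z^0)\le\gamma$. Hence the $m_i$ total at most $N\gamma/\mu^2$.
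\end{proof}

For fixed $\beta$, the cost of reaching the error $\epsilon$ is thus polynomial in $N$, $d$, $D_0$, $1/\gamma$, $1/\epsilon$ and any known upper bound on $\rho$. This includes chains with an inverse-polynomial gap whose R\'enyi entropies of order $1/2$ are $\mathcal{O}(\log N)$, which is the behavior expected at conformal critical points \cite{CC}. Without a good initial point, finding the ground state of such chains is at least as hard as factoring \cite{SCV}.

\section{The choice of the initial point}\label{sec:init}

We first give conditions under which \eqref{eq:start} can be met without prior knowledge of $\psi$, and then show that the level $\lambda_1$ in \eqref{eq:start} cannot be raised.

\subsection{Continuation and growth}

In \emph{continuation}, DMRG is applied in turn to Hamiltonians $H^{(1)},\dots,H^{(m)}$ on the same chain. The first run starts from the ground state of $H^{(0)}$, and every later run starts from the preceding output.

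In \emph{growth}, which follows White's infinite-system procedure \cite{White92,White93}, there is a Hamiltonian $H_N$ for each even length $N\ge N_0$, where $N_0\ge4$ is a fixed even number. One diagonalizes $H_{N_0}$ directly. Given the output $x$ at the length $N$, let $U$ and $V$ be its supports across the middle cut. One inserts two sites in the middle and starts the DMRG sweeps for $H_{N+2}$ from a minimizer on $U\otimes\C^d\otimes\C^d\otimes V$.

\begin{corollary}\label{cor:init}
Fix $d$ and $\gamma_0>0$. Suppose that all the Hamiltonians below satisfy Assumption \ref{ass} with gap at least $\gamma_0$, and let $0<\epsilon\le\gamma_0/4$.
\begin{enumerate}[\upshape(i)]
\item Suppose that the ground state of $H^{(0)}$ is a given product state and that $\|H^{(j+1)}-H^{(j)}\|\le\gamma_0/8$ for all $j$. Then continuation with the two-site DMRG attains the energy error $\epsilon$ for $H^{(m)}$ at a cost polynomial in $m$, $N$ and $1/\epsilon$.
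\item Let $\psi_N$ be the ground state of $H_N$. Suppose that, for each even $N\ge N_0$, the reduced density matrices of $\psi_N$ and $\psi_{N+2}$ on their first $N/2$ sites differ by at most $\gamma_0/(8(N+2))$ in trace norm, and likewise on their last $N/2$ sites. Then growth with the two-site DMRG attains the energy error $\epsilon$ for $H_N$ at a cost polynomial in $N$ and $1/\epsilon$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem \ref{thm:main} with $\beta=1/4$, it suffices to check that each run starts with energy error at most $\gamma_0/2$ and with polynomial bond dimension.

In case (i), passing from $H^{(j)}$ to $H^{(j+1)}$ changes both the smallest eigenvalue and the energy of a given unit vector by at most $\gamma_0/8$. An error at most $\gamma_0/4$ therefore becomes an error at most $\gamma_0/2$.

In case (ii), carry the run at each intermediate length $N$ to the error $\gamma_0^2/(8(N+2))$. By \eqref{eq:overlap} and $x\in U\otimes V$, we have
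\[
\|((I-P_U)\otimes I)\psi_N\|^2\le1-|\ip{\psi_N}{x}|^2\le\frac{\gamma_0}{8(N+2)}.
\]
By hypothesis, the corresponding quantity for $\psi_{N+2}$ is at most $\gamma_0/(4(N+2))$. The same holds for $V$. With $S:=U\otimes\C^d\otimes\C^d\otimes V$, we obtain
\[
\|(I-P_S)\psi_{N+2}\|^2\le\frac{\gamma_0}{2(N+2)}.
\]
The upper bound in \eqref{eq:overlap} shows that the normalization of $P_S\psi_{N+2}$ has energy error at most $\gamma_0/2$. So does the minimizer on $S$. Its bond dimension is at most $d$ times that of $x$.
\end{proof}

Part (i) applies with $m=\mathcal{O}(N)$ to every gapped path that starts at a Hamiltonian with a known product ground state and whose terms $h_i$ are uniformly Lipschitz in the path parameter $t\in[0,1]$. For such paths, DMRG itself therefore achieves the efficient simulation obtained in \cite{Hastings09}.

\subsection{Sharpness of the energy threshold}

It is well known that domain walls can trap local updates. The following example places such a trap exactly at the first excited level.

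\begin{proposition}\label{prop:sharp}
For $d=2$ and every $N=3m$, there is a Hamiltonian satisfying Assumption \ref{ass} with $\gamma=1/4$ that has the following properties. Run the two-site DMRG with any $D\ge1$, from a product state with its one-dimensional frame.
\begin{enumerate}[\upshape(i)]
\item Some product state of energy exactly $\lambda_1$ is fixed, up to a phase, by every sweep.
\item If the $N$ factors of $z^0$ are independent and uniform on the unit sphere of $\C^2$, then with probability $1-(3/4)^m$ all $z^k$ with $k\ge1$ are orthogonal to $\psi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Split the chain into $m$ blocks of three sites, with no interaction between blocks. Let $H$ be diagonal in the basis of binary strings, and let a block $s_1s_2s_3$ contribute
\[
\tfrac14s_1+\tfrac12|s_1-s_2|+\tfrac12|s_2-s_3|.
\]
The block $000$ has energy $0$, the block $111$ has energy $1/4$, and all others have energy at least $1/2$. Hence $\psi$ is the string of zeros and $\gamma=1/4$.

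Suppose that the current iterate is a product state and that $U_{i-1}$ and $V_{i+1}$ are one-dimensional. Then the matrix in Step 2 is diagonal in the binary basis of the two active sites. If its smallest entry is unique, the next iterate is again a product state. Within a block, let $\pi_j$ be the squared modulus of the coefficient of $1$ in the current $j$-th factor. There are three kinds of steps.
\begin{enumerate}[\upshape(a)]
\item On the sites $1,2$ of a block, the strings $00$ and $11$ have the block energies $\pi_3/2$ and $3/4-\pi_3/2$. The string $10$ is worse than $00$, and $01$ is worse than $11$. The step selects $11$ if $\pi_3>3/4$ and $00$ if $\pi_3<3/4$.
\item On the sites $2,3$, if the first site holds a bit, the step copies it to both sites.
\item Across two blocks, the two sites are optimized independently. The third site of the left block copies the second, if the latter holds a bit. The first site of the right block becomes $1$ if $\pi_2>3/4$ and $0$ if $\pi_2<3/4$.
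\end{enumerate}
Thus every string made of the blocks $000$ and $111$ is fixed by all steps, in either direction. A string with exactly one block $111$ proves (i).

For a random start, the initial $\pi_j$ are independent and uniform on $[0,1]$, so almost surely no tie occurs. In the first sweep, step (a) is taken before the third site of the block has been changed. Each block therefore ends as $111$ with probability $1/4$ and as $000$ otherwise, independently of the other blocks. This proves (ii).
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AHLNSV} D. Aharonov, A. W. Harrow, Z. Landau, D. Nagaj, M. Szegedy, U. Vazirani: Local tests of global entanglement and a counterexample to the generalized area law. Proc. 55th IEEE FOCS, 246--255 (2014).

\bibitem{AKLV} I. Arad, A. Kitaev, Z. Landau, U. Vazirani: An area law and sub-exponential algorithm for 1D systems. arXiv:1301.1162 (2013).

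\bibitem{ALVV} I. Arad, Z. Landau, U. Vazirani, T. Vidick: Rigorous RG algorithms and area laws for low energy eigenstates in 1D. Commun. Math. Phys. 356, 65--105 (2017).

\bibitem{BFHP} V. Borovik, H. Friedman, S. Ho\c{s}ten, M. Pfeffer: Numerical algebraic geometry for energy computations on tensor train varieties. arXiv:2512.06939 (2025).

\bibitem{CCS} J.-F. Cai, E. J. Cand\`es, Z. Shen: A singular value thresholding algorithm for matrix completion. SIAM J. Optim. 20, 1956--1982 (2010).

\bibitem{CC} P. Calabrese, J. Cardy: Entanglement entropy and quantum field theory. J. Stat. Mech., P06002 (2004).

\bibitem{DS} S. V. Dolgov, D. V. Savostyanov: Alternating minimal energy methods for linear systems in higher dimensions. SIAM J. Sci. Comput. 36, A2248--A2271 (2014).

\bibitem{Eisert} J. Eisert: Computational difficulty of global variations in the density matrix renormalization group. Phys. Rev. Lett. 97, 260501 (2006).

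\bibitem{EHK} M. Espig, W. Hackbusch, A. Khachatryan: On the convergence of alternating least squares optimisation in tensor format representations. arXiv:1506.00062 (2015).

\bibitem{GLvD} A. Gleis, J.-W. Li, J. von Delft: Controlled bond expansion for density matrix renormalization group ground state search at single-site costs. Phys. Rev. Lett. 130, 246402 (2023).

\bibitem{HLOVV} J. Haegeman, C. Lubich, I. Oseledets, B. Vandereycken, F. Verstraete: Unifying time evolution and optimization with matrix product states. Phys. Rev. B 94, 165116 (2016).

\bibitem{Hastings07} M. B. Hastings: An area law for one-dimensional quantum systems. J. Stat. Mech., P08024 (2007).

\bibitem{Hastings09} M. B. Hastings: Quantum adiabatic computation with a constant gap is not useful in one dimension. Phys. Rev. Lett. 103, 050502 (2009).

\bibitem{HRS} S. Holtz, T. Rohwedder, R. Schneider: The alternating linear scheme for tensor optimization in the tensor train format. SIAM J. Sci. Comput. 34, A683--A713 (2012).

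\bibitem{HHS} C. Hubig, J. Haegeman, U. Schollw\"ock: Error estimates for extrapolations with matrix-product states. Phys. Rev. B 97, 045125 (2018).

\bibitem{KK} D. Kim, T. Kuwahara: Spectral small-incremental-entangling: breaking quasi-polynomial complexity barriers in long-range interacting systems. Preprint (2025).

\bibitem{LVV} Z. Landau, U. Vazirani, T. Vidick: A polynomial time algorithm for the ground state of one-dimensional gapped local Hamiltonians. Nature Phys. 11, 566--569 (2015).

\bibitem{RU} T. Rohwedder, A. Uschmajew: On local convergence of alternating schemes for optimization of convex problems in the tensor train format. SIAM J. Numer. Anal. 51, 1134--1162 (2013).

\bibitem{Schollwoeck} U. Schollw\"ock: The density-matrix renormalization group in the age of matrix product states. Ann. Phys. 326, 96--192 (2011).

\bibitem{SCV} N. Schuch, I. Cirac, F. Verstraete: Computational difficulty of finding matrix product ground states. Phys. Rev. Lett. 100, 250501 (2008).

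\bibitem{SGS} S. Shalev-Shwartz, A. Gonen, O. Shamir: Large-scale convex minimization with a low-rank constraint. Proc. 28th ICML (2011).

\bibitem{Uschmajew15} A. Uschmajew: A new convergence proof for the higher-order power method and generalizations. arXiv:1407.4586 (2014).

\bibitem{White92} S. R. White: Density matrix formulation for quantum renormalization groups. Phys. Rev. Lett. 69, 2863--2866 (1992).

\bibitem{White93} S. R. White: Density-matrix algorithms for quantum renormalization groups. Phys. Rev. B 48, 10345--10356 (1993).

\bibitem{ZVFVH} V. Zauner-Stauber, L. Vanderstraeten, M. T. Fishman, F. Verstraete, J. Haegeman: Variational optimization algorithms for uniform matrix product states. Phys. Rev. B 97, 045145 (2018).

\bibitem{ZZL} J. Zhou, N. Zhang, Q. Li: A min-max reformulation and proximal algorithms for a class of structured nonsmooth fractional optimization problems. arXiv:2501.02254 (2025).

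\end{thebibliography}

\end{document}
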